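\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbb B}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\T}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\inte}{int}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\numberwithin{equation}{section}

\title{The Fatou problem for quasiregular mappings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every bounded $K$-quasiregular mapping of the unit ball of $\R^n$ has nontangential limits on a set of Hausdorff dimension at least $\beta(n,K)>0$. For $n\ge3$ it was not known that even one radial limit must exist. The theorem extends to bounded solutions of the heterogeneous distortion inequality, to $\mathcal A$-harmonic functions, and to quasiminimizers. Conversely, for every $n\ge3$ and $\eps>0$ we construct a bounded quasiregular mapping that has radial limits only on a set of dimension less than $\eps$. In particular, radial limits need not exist almost everywhere.
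\end{abstract}

\maketitle

\section{Introduction}

Let $\B$ be the unit ball of $\R^n$, $n\ge2$. A continuous map $f\in W^{1,n}_{\rm loc}(\B,\R^n)$ is \emph{$K$-quasiregular} if $|Df|^n\le KJ_f$ almost everywhere. Kangasniemi and Onninen \cite{KO} studied the more general \emph{heterogeneous distortion inequality}
\begin{equation}\label{het}
|Df|^n\le KJ_f+\sigma^n|f|^n .
\end{equation}
Both theories ask which theorems on holomorphic functions follow from a distortion inequality alone. Liouville's theorem has a version for \eqref{het} \cite{KO}, and so do Riemann's removability theorem and the great Picard theorem \cite{KZ}. Fatou's theorem on boundary values has had no counterpart for $n\ge3$, even when $\sigma=0$. The \emph{Fatou problem} consists of two questions.
\begin{enumerate}
\item Must a bounded quasiregular map of $\B$ have a radial limit at some point?
\item Must it have radial limits almost everywhere?
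\end{enumerate}
See \cite[\S8.4]{Ma}, \cite{Ra}, and, for the state of the problem in 2026, \cite[\S2]{AC}. We show that the answers are yes and no, respectively.

\subsection*{Previous results}
In the plane, Stoilow factorization gives limits on a set of positive dimension. This set can have measure zero \cite{BA} and arbitrarily small dimension \cite{T}. There is no such factorization for $n\ge3$.

In higher dimensions, Martio and Rickman \cite{MR} obtained limits almost everywhere under a growth condition on the multiplicity; see \cite{KMV,LV} for refinements. Rajala \cite{Ra} proved that quasiregular \emph{local homeomorphisms} have radial limits at infinitely many points. In the negative direction, Martio--Srebro \cite{MS}, Heinonen--Rickman \cite{HR} and Pankka--Wu \cite{PW} constructed bounded quasiregular maps whose radial limits fail on sets of dimension arbitrarily close to $n-1$.

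The coordinates of a quasiregular map are $\mathcal A$-harmonic with $p=n$. This means that they solve $\operatorname{div}\mathcal A(x,\nabla u)=0$, where $\mathcal A$ is measurable in $x$, $\mathcal A(x,\xi)\cdot\xi\ge c|\xi|^p$ and $|\mathcal A(x,\xi)|\le C|\xi|^{p-1}$. For linear equations there is a Fatou theorem with respect to elliptic measure \cite{CFMS}. For the $p$-Laplacian, Wolff \cite{W} showed that limits can fail almost everywhere, while they exist on a set of positive dimension by \cite{MW,FGMS}. The latter results use the nondivergence form of the equation, which is unavailable for measurable coefficients.

\subsection*{New results}
Let $\mathcal F(f)\subset\partial\B$ be the set where $f$ has a nontangential limit, and denote this limit by $f^*$. Dimension means Hausdorff dimension. We always use continuous representatives.

\begin{main}\label{A}
Let $n\ge2$ and $K\ge1$. There is $\beta=\beta(n,K)>0$ such that every bounded $K$-quasiregular map $f\colon\B\to\R^n$ has the following properties.
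\begin{enumerate}
\item[(a)] $\dim(\mathcal F(f)\cap U)\ge\beta$ for every nonempty relatively open $U\subset\partial\B$.
\item[(b)] For each $x\in\B$ there is a probability measure $\omega_x$ on $\mathcal F(f)$, vanishing on sets of dimension less than $\beta$, such that $f(x)=\int f^*\,d\omega_x$.
\end{enumerate}
Part (a) also holds, with $\beta=\beta(n,K,q)$, for every bounded $W^{1,n}_{\rm loc}$ solution of \eqref{het} with $\sigma\in L^q(\B)$, $q>n$.
\end{main}

By (b), $\sup|f|=\sup|f^*|$, and $f\equiv0$ whenever $f^*=0$ outside a set of dimension less than $\beta$. The next theorem shows that $\beta$ cannot be independent of $K$. It also shows that the uniqueness theorem of F.~and M.~Riesz fails in space.

\begin{main}\label{B}
Let $n\ge3$ and $\eps>0$.
\begin{enumerate}
\item[(a)] There is a bounded quasiregular map $\B\to\R^n$ that has radial limits only on a set of dimension less than $\eps$.
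\item[(b)] There is a nonconstant bounded quasiregular map $\B\to\R^n$ that has nontangential limit $0$ outside a set of dimension less than $\eps$.
\end{enumerate}
\end{main}

Theorem \ref{A}(a) is a case of a more general result. Fix $1<p<\infty$, $Q\ge1$, $\max(n,p)<q<\infty$ and $0\le g\in L^q(\Omega)$. Call $u\in W^{1,p}_{\rm loc}(\Omega)$ a \emph{quasiminimizer} if
\begin{equation}\label{qm}
\int_{\{\varphi\ne0\}}|\nabla u|^p\le Q\int_{\{\varphi\ne0\}}\bigl(|\nabla(u+\varphi)|^p+g^p\bigr)
\end{equation}
for all compactly supported $\varphi\in W^{1,p}(\Omega)$. Call $f\colon\Omega\to\R^m$ \emph{admissible} if $a\cdot f$ satisfies \eqref{qm}, with the same $p,Q,g$, for every unit vector $a$.

\begin{main}\label{C}
There is $\beta=\beta(n,p,q,Q)>0$ such that $\dim(\mathcal F(f)\cap U)\ge\beta$ for every bounded admissible $f\colon\B\to\R^m$ and every nonempty relatively open $U\subset\partial\B$. In particular, this holds for bounded $\mathcal A$-harmonic functions, for all $1<p<\infty$.
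\end{main}

\subsection*{Method}
The new idea behind Theorem \ref{C} is to linearize $f$ at a fixed hyperbolic scale, instead of linearizing its equation. A separation argument writes $f(x)$ as an average of values of $f$ at nearby points which, in logarithmic mean, are closer to the boundary. Thus $f$ is a martingale, up to a summable error, for a Markov chain that drifts to the boundary. The Fatou theorem for such a chain is in the spirit of Ancona \cite{An}. We prove the version we need, using the box argument of Bass and Burdzy \cite{BB}.

Theorem \ref{B} is a piecewise linear construction. It uses Alexander's device of replacing a negatively oriented cell by its complement \cite{Al}, and the insertion of sheets familiar from \cite{Ri,HR,PW}.

\subsection*{Notation}
We write $\HH=\{x=(x',x_n):x_n>0\}$ and call $x_n$ the \emph{height} of $x$. The hyperbolic distance in $\HH$ is $d_\HH$. Euclidean balls in $\R^n$ are denoted by $B(x,r)$, and those in $\partial\HH=\R^{n-1}$ by $D(\xi,r)$.

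\section{A mean value property}

\begin{lemma}\label{adm}
A bounded solution of \eqref{het} with $\sigma\in L^q$, $q>n$, is admissible with $p=n$, $Q=nK^n$ and $g=\|f\|_\infty\sigma$.
\end{lemma}

\begin{proof}
After rotating the target we may assume $a=e_1$. The Jacobian is a null Lagrangian, and $\nabla\varphi=0$ a.e.\ on $\{\varphi=0\}$. Hence, with all integrals over $\{\varphi\ne0\}$,
\[
\int|Df|^n\le K\int J_{f+\varphi e_1}+\int g^n\le K\int|\nabla(f_1+\varphi)|\,|Df|^{n-1}+\int g^n .
\]
Young's inequality gives $\int|Df|^n\le K^n\int|\nabla(f_1+\varphi)|^n+n\int g^n$.
\end{proof}

Testing \eqref{qm} with $\varphi=\mp\eta(u-k)_\pm$, where $\eta$ is a cutoff, and filling the hole gives the De Giorgi inequalities \cite[Ch.~6]{G}
\begin{equation}\tag{DG$_\pm$}
\int_{B_r}|\nabla(u-k)_\pm|^p\le\frac{C}{(R-r)^p}\int_{B_R}(u-k)_\pm^p+C\chi^p\bigl|B_R\cap\{(u-k)_\pm>0\}\bigr|^{1-p/q}
\end{equation}
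for all $k\in\R$ and concentric balls $B_r\Subset B_R\Subset\Omega$. Here $\chi=\|g\|_q$. Put $\alpha=1-n/q$. We use three standard consequences; see \cite{DT} and \cite[Ch.~7]{G}. The constants $C_0\ge1$ and $p_0,\gamma>0$ depend only on $n,p,q,Q$.
\begin{itemize}
\item[(W)] If $u\ge0$ satisfies (DG$_-$) in $B(x,2r)$, then
\[
\Bigl(\frac1{|B(x,r)|}\int_{B(x,r)}u^{p_0}\Bigr)^{1/p_0}\le C_0\Bigl(\inf_{B(x,r)}u+\chi r^\alpha\Bigr).
\]
\item[(H)] If $u\ge0$ satisfies both inequalities in $B(x,2r)$, then
\[
\sup_{B(x,r)}u\le C_0\Bigl(\inf_{B(x,r)}u+\chi r^\alpha\Bigr).
\]
\item[(C)] If $u$ satisfies both inequalities in $B(x,r)$, then $u$ is continuous, and for $0<\delta<1$,
\[
\osc_{B(x,\delta r)}u\le C_0\delta^\gamma\bigl(\osc_{B(x,r)}u+\chi r^\alpha\bigr).
\]
\end{itemize}

Fix a dense sequence $(\zeta_j)_{j\ge1}$ in $B(0,1/4)$. For $x\in\HH$ and a constant $L\ge2$, put
\[
\nu_x=\sum_{j\ge1}2^{-j}\delta_{x+x_n\zeta_j},\qquad
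R(x)=\{y:|y-x|\le Lx_n,\ y_n\ge x_n/32\}.
\]
For a constant $0<\theta\le1/4$, we consider probability measures $P_x$, carried by countable sets, such that
\begin{equation}\label{P}
P_x(R(x))=1,\qquad \int\log\frac{y_n}{x_n}\,dP_x(y)\le-\frac12,\qquad P_x\ge\theta\nu_x .
\end{equation}

\begin{lemma}[Mean value property]\label{mv}
There are $L$ and $\theta$, depending only on $n,p,q,Q$, with the following property. If $f$ is admissible in $\Omega\subset\HH$ and $R(x)\subset\Omega$, then there is $P_x$ satisfying \eqref{P} and
\begin{equation}\label{bar}
\Bigl|\int f\,dP_x-f(x)\Bigr|\le L\chi x_n^\alpha .
\end{equation}
\end{lemma}

\begin{proof}
Let $c=2^{-1/p_0}/C_0$. Choose an integer $N\ge1$ with
\begin{equation}\label{N}
(1-c)^N\bigl(3+\log(2^N+2)\bigr)\le1,
\end{equation}
and set $L=2^N+1$ and $\theta=1/(4C_0)$. Write $\epsilon=\chi x_n^\alpha$ and $\ell(y)=\log(y_n/x_n)$. Define $b\in\R^m$ by
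\begin{equation}\label{b}
f(x)=\theta\int f\,d\nu_x+(1-\theta)b .
\end{equation}
We claim that the convex sets
\[
\mathcal K=\operatorname{conv}\{(f(y)-b,\ell(y)):y\in R(x)\},\qquad
\mathcal C=\{(v,s):|v|\le L\epsilon,\ s\le-1\}
\]
intersect. A common point gives a finitely supported probability measure $\mu$ on $R(x)$ with $|\int f\,d\mu-b|\le L\epsilon$ and $\int\ell\,d\mu\le-1$. Since $\int\ell\,d\nu_x\le\log(5/4)$, the measure $P_x=\theta\nu_x+(1-\theta)\mu$ then satisfies \eqref{P} and \eqref{bar}.

Suppose the sets are disjoint. As $\mathcal K$ is compact and $\mathcal C$ is closed, strict separation gives $a\in\R^m$ and $t\ge0$ such that
\begin{equation}\label{sep}
u(y):=a\cdot(f(y)-b)>L\epsilon|a|-t\bigl(1+\ell(y)\bigr)\qquad(y\in R(x)).
\end{equation}
On the flat bottom of $R(x)$ we have $\ell=-\log32<-3$, so $a\ne0$. Normalize $|a|=1$. Then $u$ is a quasiminimizer, and $u>L\epsilon+2t$ on the bottom of $R(x)$.

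Let $z=(x',x_n/32)$. The closed upper half of $B(z,2^Nx_n)$ lies in $R(x)$. Define $w=(L\epsilon+2t-u)_+$ on this half and $w=0$ on the lower half. By \eqref{sep},
\[
0\le w\le t\bigl(3+\log(L+1)\bigr).
\]
The function $w$ vanishes near the dividing disc. So for $k\ge0$ we may use $\varphi=\eta(w-k)_+$ in \eqref{qm}, and the usual computation gives (DG$_+$) for $w$ in $B(z,2^Nx_n)$. The case $k<0$ follows from the case $k=0$.

Put $M(r)=\sup_{B(z,r)}w$. The function $M(2r)-w$ equals $M(2r)$ on half of $B(z,r)$, so (W) gives
\[
M(r)\le(1-c)M(2r)+\chi r^\alpha .
\]
Iterating from $r=x_n$ and using \eqref{N}, we get $w(x)\le M(x_n)\le t+2^N\epsilon$. Therefore
\[
u(x)\ge t+\epsilon .
\]
In particular $u(x)>0$; when $t=0$ this follows from \eqref{sep}.

By \eqref{sep} we also have $u+2t\ge0$ on $B(x,x_n/2)$. Hence (H) gives
\[
u\le C_0\bigl(u(x)+2t+\epsilon\bigr)\le3C_0u(x)\qquad\text{on }B(x,x_n/4).
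\]
But then \eqref{b} yields $u(x)=\theta\int u\,d\nu_x\le\frac34u(x)$, a contradiction.
\end{proof}

\section{Markov chains that drift to the boundary}

Let $(P_x)_{x\in\HH}$ be any family satisfying \eqref{P}. Let $(X_k)$ be the Markov chain with these transition probabilities, let $\PP_x$ be its law when $X_0=x$, and let $Y_k$ be the height of $X_k$. From a given starting point the chain lives on a countable set, so no measurability of $x\mapsto P_x$ is needed. The conditions \eqref{P} are invariant under dilations and horizontal translations. Unless stated otherwise, constants in this section depend only on $n,L,\theta$.

\begin{prop}\label{chain}
There is $\beta=\beta(n,L,\theta)>0$ such that the following hold for every starting point $x$.
\begin{enumerate}
\item[(a)] Almost surely, $\sum_kY_k^s<\infty$ for all $s>0$, and $X_k$ converges to a point $X_\infty\in\partial\HH$.
\item[(b)] The law $\omega_x$ of $X_\infty$ satisfies $\omega_x(D(\xi,r))\le C(r/x_n)^\beta$ for all $\xi$ and $r$.
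\item[(c)] Let $E\subset\HH$ and $0<\delta<1/2$, and put $E_\delta=\bigcup_{z\in E}B(z,\delta z_n)$. Almost surely, if some sequence in $E$ converges nontangentially to $X_\infty$, then $X_k\in E_\delta$ for infinitely many $k$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: proof of (a).} The function $\log(y_n/x_n)$ is uniformly bounded on $R(x)$ and has mean at most $-1/2$. Expanding the exponential, we find $\kappa,\rho\in(0,1)$ with $\int y_n^\kappa\,dP_x\le\rho x_n^\kappa$. Thus
\begin{equation}\label{decay}
\EE_xY_k^\kappa\le\rho^kx_n^\kappa .
\end{equation}
By Borel--Cantelli, $Y_k$ decays exponentially almost surely. Since $|X_{k+1}-X_k|\le LY_k$, this proves (a). Using $(\sum Y_k)^\kappa\le\sum Y_k^\kappa$, we also get
\begin{equation}\label{stay}
\PP_x\Bigl(\sup_k|X_k-x|\ge r\Bigr)\le C(x_n/r)^\kappa .
\end{equation}
Fix $\eps_0\in(0,1)$ so small that a chain started at height at most $\eps_0r$ stays within $r/2$ of its starting point with probability at least $1/2$.

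\smallskip
\emph{Step 2: steering.} For $x,z\in\HH$ and $0<\delta<1/2$,
\begin{equation}\label{steer}
\PP_x\bigl(X_k\in B(z,\delta z_n)\text{ for some }k\le C(1+d_\HH(x,z))\bigr)\ge c_\delta e^{-Cd_\HH(x,z)} .
\end{equation}
Indeed, if $d_\HH(y,v)\le1/10$, then $|v-y|<y_n/8$. By density of $(\zeta_j)$ and compactness, $\theta\nu_y$ then gives mass at least $c(\delta')>0$ to the hyperbolic ball of radius $\delta'$ about $v$. Choose points spaced at most $1/20$ apart on the geodesic from $x$ to $z$, and require the chain to land near them in turn. Taking $\delta'=1/20$ in all steps but the last gives \eqref{steer}.

\smallskip
\emph{Step 3: proof of (b).} Let $\xi\in\partial\HH$, $y\in\HH$ and $r=|y-\xi|$. We claim that
\begin{equation}\label{avoid}
\PP_y\bigl(\text{the chain never enters }B(\xi,cr)\bigr)\ge c
\end{equation}
for some $c\in(0,1/2)$. If $y_n\le\eps_0r$, this follows from the choice of $\eps_0$. Otherwise take $z$ with $|z'-\xi|=2r$ and $z_n=\eps_0r/2$. Then $d_\HH(y,z)\le C$. With probability bounded below, the chain enters $B(z,z_n/4)$ in a bounded number of steps and afterwards stays within $r/2$ of its entrance point. During the initial steps its height is at least a fixed multiple of $r$. This proves \eqref{avoid}.

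Put $\Gamma=1+32L$. Since $|X_{k+1}-X_k|\le32LY_{k+1}$,
\begin{equation}\label{jump}
|X_k-\xi|\le\Gamma|X_{k+1}-\xi| .
\end{equation}
Let $r_j=(c/\Gamma)^jx_n$. When the chain started at $x$ first enters $B(\xi,r_j)$, it is at distance at least $r_j/\Gamma$ from $\xi$. By \eqref{avoid} and the strong Markov property, it enters $B(\xi,r_j)$ with probability at most $(1-c)^j$. This gives (b).

\smallskip
\emph{Step 4: a shadow estimate.} From now on constants may also depend on $\delta$ and on a number $A\ge1$. We show that, whenever $x_n\ge3Az_n$,
\begin{equation}\label{shadow}
\omega_x\bigl(D(z',Az_n)\bigr)\le C\,\PP_x\bigl(\text{the chain visits }B(z,\delta z_n)\bigr).
\end{equation}
We may assume $z=e_n$. Let $w(y)=\omega_y(D(0,A))$, and let $h(y)$ be the probability of visiting $B(e_n,\delta)$ from $y$. Then $w(X_k)$ is a martingale and $h(X_k)$ is a supermartingale. For $0\le s\le1$ put
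\[
S(s)=\{y\in\HH:3A-s\le|y|\le3A\Gamma+s\}.
\]
By \eqref{stay} and \eqref{steer} there is $M$ such that
\begin{equation}\label{wh}
w(y)\le Cy_n^\kappa,\qquad h(y)\ge c\,y_n^M\qquad(y\in S(1)).
\end{equation}
In particular, the numbers
\[
m_j=\sup\{w(y)/h(y):y\in S(2^{-j/2}),\ y_n>2^{-j}\},\qquad j\ge0,
\]
are finite, and $m_0\le C$.

Let $y\in S(2^{-(j+1)/2})$ with $2^{-j-1}<y_n\le2^{-j}$, and start the chain at $y$. Let $T$ be the first time that its height exceeds $2^{-j}$, and let $N_j=\lfloor2^{j/2}/(4L)\rfloor$. Up to and including time $T\wedge N_j$ the chain moves at most $N_jL2^{-j}\le2^{-j/2}/4$, so it stays in $S(2^{-j/2})$. Optional stopping, \eqref{wh} and \eqref{decay} give
\[
w(y)=\EE_yw(X_{T\wedge N_j})\le m_j\EE_yh(X_{T\wedge N_j})+C\EE_yY_{N_j}^\kappa\le m_jh(y)+C\rho^{N_j}.
\]
Hence $m_{j+1}\le m_j+C2^{Mj}\rho^{N_j}$. These increments are summable, so $w\le Ch$ on $S(0)$.

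By \eqref{jump}, a path that starts at $x$ and converges to a point of $D(0,A)$ must visit $S(0)$. Stopping at the first visit gives $w(x)\le Ch(x)$, which is \eqref{shadow}.

\smallskip
\emph{Step 5: proof of (c).} Fix an integer $A\ge1$. Let $\Xi$ be the $G_\delta$ set of points that lie in discs $D(z',Az_n)$, $z\in E$, of arbitrarily small radius. The $5r$-covering lemma gives countably many points $z^i\in E$, of height at most $x_n/(15A)$, such that the discs $D_i=D((z^i)',Az^i_n)$ are disjoint and the discs $5D_i$ cover $\Xi$.

Put $B_i=B(z^i,\delta z^i_n)$. For $y\in B_i$ we have $\omega_y(D_i)\ge c$: steer the chain to a point near $((z^i)',\eps_0z^i_n/2)$ and use the choice of $\eps_0$. By \eqref{shadow}, with $5A$ in place of $A$, and the strong Markov property,
\[
\omega_x(\Xi)\le C\sum_i\PP_x(\text{visit }B_i)\le C\sum_i\PP_x(\text{visit }B_i,\ X_\infty\in D_i)\le C\,\PP_x(\text{visit }E_\delta).
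\]
The last step uses the disjointness of the $D_i$. The constant does not depend on $x$.

Let $V_j$ be the event that $E_\delta$ is visited at some time $\ge j$. Applying the last inequality at $X_k$, with $k\ge j$, gives
\[
\PP_x(X_\infty\in\Xi\mid X_0,\dots,X_k)\le C\,\PP_x(V_j\mid X_0,\dots,X_k).
\]
Let $k\to\infty$. L\'evy's zero--one law gives $\mathbf 1_{\{X_\infty\in\Xi\}}\le C\mathbf 1_{V_j}$ almost surely. Since $j$ and $A$ are arbitrary, (c) follows.
\end{proof}

\section{Existence of limits}

\begin{proof}[Proof of Theorem \ref{C}]
Similarities and bi-Lipschitz changes of variables preserve admissibility, nontangential limits and dimension. They change $Q$ by a factor depending only on $n$, $p$ and the bi-Lipschitz constant. So we may assume that $f$ is bounded and admissible in $\Omega=\HH\cap B(0,4)$, and look for limits on $D(0,1)$.

If $R(x)\subset\Omega$, take $P_x$ from Lemma \ref{mv}. For the other $x\in\HH$, let $P_x=\theta\nu_x+(1-\theta)\delta_{(x',x_n/32)}$. Then \eqref{P} holds everywhere. Extend $f$ by zero to $\HH$. By \eqref{stay} we can choose the starting point $x$ so that the event $G=\{|X_\infty|<1\}$ has positive probability.

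The process
\[
f(X_k)-\sum_{j<k}\Bigl(\int f\,dP_{X_j}-f(X_j)\Bigr)
\]
is a martingale with bounded increments. On $G$ we have $R(X_j)\subset\Omega$ for large $j$, so the series converges absolutely almost surely on $G$, by \eqref{bar} and Proposition \ref{chain}(a). A martingale with bounded increments converges almost surely on the event that it is bounded. Hence $Z=\lim f(X_k)$ exists almost surely on $G$.

Let $b\in\mathbb Q^m$, let $\eta>0$ be rational, and put
\[
E=\{z\in\HH\cap B(0,2):|f(z)-b|>3\eta\}.
\]
By (C) there is $\delta>0$ such that $|f-b|>2\eta$ on $E_\delta$. If $|Z-b|<\eta$, the chain therefore visits $E_\delta$ only finitely often. By Proposition \ref{chain}(c), almost surely on $G\cap\{|Z-b|<\eta\}$, every nontangential cluster value of $f$ at $X_\infty$ lies within $3\eta$ of $b$.

There are only countably many pairs $(b,\eta)$. Thus, almost surely on $G$, the map $f$ has nontangential limit $Z$ at $X_\infty$. The set of points of $D(0,1)$ where $f$ has a nontangential limit therefore has positive $\omega_x$-measure. By Proposition \ref{chain}(b) and the mass distribution principle, its dimension is at least $\beta$.
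\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Part (a) and its extension to \eqref{het} follow from Lemma \ref{adm} and Theorem \ref{C}. When $\sigma=0$ we take $q=2n$.

For (b), transfer $f$ to $\Omega=\HH$ by a M\"obius map. Now $\chi=0$ and Lemma \ref{mv} applies at every point, so $f(X_k)$ is a bounded martingale. The preceding proof, applied to each event $\{|X_\infty|<j\}$, identifies its limit with $f^*(X_\infty)$. Hence $f(x)=\int f^*\,d\omega_x$, and Proposition \ref{chain}(b) shows that $\omega_x$ vanishes on sets of dimension less than $\beta$.
\end{proof}

The assumption $q>n$ cannot be weakened to $q=n$. Points have zero $n$-capacity, so there is a continuous $v\in W^{1,n}(\B)$, $0\le v\le1$, that equals $1$ on a hyperbolic net and vanishes outside small disjoint balls about the net points. As in \cite{KO}, the map $(e^v,0,\dots,0)$ satisfies \eqref{het} with $\sigma=|\nabla v|\in L^n$. It has no nontangential limits.

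\section{Maps with few radial limits}

The notation in this section is independent of the previous ones. Put $d=n-1\ge2$.

\begin{prop}\label{F}
For every $\eps>0$ there are a quasiregular map $F\colon\HH\to\HH$ and a set $\mathcal E\subset\R^d$ with $\dim\mathcal E<\eps$ such that $F_n$ tends to $+\infty$ nontangentially at every point of $\R^d\setminus\mathcal E$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{B}, given Proposition \ref{F}]
Let $T\colon\B\to\HH$ be a sense-preserving M\"obius map. The map $T^{-1}\circ F\circ T-T^{-1}(\infty)$ proves (b).

For (a) we use an analogue of $z\mapsto z^i$. For $y\in\HH$ put $t=\log|y|$ and $v=y'/(|y|+y_n)$, so that $|v|<1$. Define
\[
\Phi(y)=\bigl((2+v_1)\cos t,\ \pm(2+v_1)\sin t,\ v_2,\dots,v_d\bigr).
\]
This map is bounded. It is locally bi-Lipschitz, with a uniform constant, from the conformal metric $|dy|/|y|$ to the Euclidean metric. So it is quasiregular for one choice of sign. It has no limit along any curve tending to $\infty$. Hence $\Phi\circ F\circ T$ has no radial limit outside $T^{-1}(\mathcal E\cup\{\infty\})$.
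\end{proof}

We build $F$ in horizontal layers, each divided into prisms. On the bottom of a prism, $F_n$ will be much larger than on its top, except in a tiny simplex. The main tool is an extension lemma whose bottom values come from a list that does not depend on the geometry of the given data. This prevents distortion from accumulating.

We use standard piecewise linear (PL) topology \cite{RS}: general position, regular neighbourhoods, the annulus theorem, and extension of homeomorphisms by coning. We also use that an orientation-preserving PL homeomorphism of a ball or sphere is PL isotopic to the identity, and that removing from a PL $n$-ball an $n$-ball that meets its boundary in a $d$-ball leaves, after closure, an $n$-ball.

A PL map between oriented $n$-manifolds is \emph{positive} if it is affine, injective and orientation-preserving on each $n$-simplex of some triangulation. A \emph{tiling} for a continuous map on a $j$-dimensional polyhedron is a finite decomposition of its domain into convex $j$-polytopes with disjoint interiors, on each of which the map is affine and injective.

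\subsection{The model maps}
Fix $\Lambda>2$. Let $S\subset\R^n$ be an $n$-simplex with $0\in\inte S$, with one vertex $-e_n/4$, and with the opposite facet $\tau$ in $\{u_n=2\Lambda\}$. Let $b_0,\dots,b_d$ be the vertices of $\frac12\tau$. They form a basis of $\R^n$. Put
\[
\Sigma^+=\tau,\qquad\Sigma^-=\overline{\partial S\setminus\tau},\qquad Z=\{tu:u\in\partial\tau,\ \tfrac12\le t\le1\}.
\]
Note that $u_n\ge\Lambda$ on $Z$.

Let $\Delta=\{x\in\R^d:1\ge x_1\ge\dots\ge x_d\ge0\}$, with vertices labelled $0,\dots,d$. Let $\iota\colon\Delta\to\tau$ be the affine map sending vertex $i$ to $2b_i$. Write $\Delta_s$ for $\Delta$ scaled by the factor $s$ about its barycentre.

We shall \emph{cross-glue} sheets along a slit of codimension one, as for Riemann surfaces: cut both sheets along the slit, and attach each bank in one sheet to the opposite bank in the other. Near the slit, the result is the double cover branched along its rim.

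For each sign, fix two disjoint $(d-1)$-simplices $E_0,E_1$ in the interior of a facet of $S$ contained in $\Sigma^\pm$. For $j\ge0$, arrange $\Sigma^\pm$ and then $2j$ copies of $\partial S$ in a row. Cross-glue neighbours along $E_0,E_1,E_0,\dots,E_1$ in turn. Each step is a connected sum with a sphere. So the result $Y_j^\pm$ is a PL $d$-ball with boundary $\partial\tau$, and it has a natural projection to $\partial S$.

\begin{lemma}\label{param}
There are PL homeomorphisms $\Delta\to Y_j^\pm$, equal to $\iota$ on $\partial\Delta$, with the following property. Their projections $\gamma_j^\pm\colon\Delta\to\partial S$ have tilings in which every point lies in at most $N_0$ tiles, where $N_0$ is independent of $j$.
\end{lemma}

\begin{proof}
For $j=0$ take any such homeomorphism. For $j\ge1$, the cuts over $E_0$ divide $Y_j^\pm$ into an initial annulus, $j-1$ copies of a second annulus, and a final ball. The second annulus and the ball each consist of two consecutive cut spheres. None of these three pieces depends on $j$.

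Each interface is the $(d-1)$-sphere formed by the two banks of $E_0$. Fix one suitably oriented PL parametrization of it by $\partial\Delta$. By the isotopy theorem, we can parametrize the two annuli by $\Delta\setminus\inte\Delta_{1/2}$, and the ball by $\Delta$, using this parametrization on the interfaces and $\iota$ on the outer boundary.

Place rescaled copies of these maps on the shells $\Delta_{2^{-i}}\setminus\inte\Delta_{2^{-i-1}}$, $0\le i<j$, and on $\Delta_{2^{-j}}$. Only three fixed PL maps occur for each sign, and every point lies in at most two pieces.
\end{proof}

For $0<s\le1/2$ define the \emph{model map} $\psi_j^\pm\colon\Delta\to S$ as follows. On $\Delta_s$ it is the rescaled copy of $\gamma_j^\pm$. The sets $\Delta\setminus\inte\Delta_s$ and $Z$ are unions of frusta over the facets of $\Delta$ and $\tau$, respectively. Give these frusta the standard staircase triangulations determined by the order of the vertices. On $\Delta\setminus\inte\Delta_s$, let $\psi_j^\pm$ be the simplicial homeomorphism onto $Z$ that equals $\frac12\iota$ on $\partial\Delta$. This part has $d(d+1)$ tiles. For fixed $j$, the Lipschitz constant of $\psi_j^\pm$ is $O(1/s)$.

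\subsection{The extension lemma}
Let $W=\Delta\times[0,1]$, with either orientation. Its \emph{bottom} is $\Delta\times\{0\}$, which we identify with $\Delta$. Its \emph{lid} is the union of its other facets.

\begin{lemma}\label{ext}
Let $g$ be a continuous map from the lid to $\frac12S$ that equals $\frac12\iota$ on $\partial\Delta$ and has a tiling with at most $m$ tiles. Then, for some $j\le m$ and some sign, $g$ extends to a positive PL map $W\to S$ that equals $\psi_j^\pm$ on the bottom.
\end{lemma}

\begin{proof}
\emph{Step 1: an extension with holes.} Fix $c\in\inte W$. Choose $o\in\inte\frac12S$ close to $0$ and outside the hyperplanes spanned by the images of the tiles. For each tile $P$, extend $g$ affinely to the cone $cP$ by sending $c$ to $o$. The image is a convex $n$-polytope $U_P\subset\frac12S$.

If this affine map preserves orientation, keep it. Otherwise remove a small open $n$-simplex, a \emph{hole}, from the interior of $cP$. Map the remaining shell by a PL homeomorphism onto $S\setminus\inte U_P$, keeping the values on $\partial(cP)$. The image now lies on the other side of $\partial U_P$, so the new map preserves orientation.

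It remains to treat the cone $c\Delta$. Its lateral boundary has been mapped onto the cone from $o$ over $\frac12\partial\tau$. This cone, together with $Z$, separates $S$ into two PL $n$-balls. One is $\operatorname{conv}(o,\frac12\tau)\cup\operatorname{conv}(\frac12\tau,\tau)$, which meets $\partial S$ in $\Sigma^+$. The other meets $\partial S$ in $\Sigma^-$. With $\psi_0^\pm$ on the bottom, the boundary values extend to a PL homeomorphism of $c\Delta$ onto the corresponding ball. For exactly one sign it preserves orientation. Fix that sign.

We now have a positive map $G\colon W'\to S$, where $W'$ is $W$ with $j\le m$ holes removed. It maps $M_0=\Delta_s$ homeomorphically onto $\Sigma^\pm$, and the boundaries $M_1,\dots,M_j$ of the holes homeomorphically onto $\partial S$. In the interior of $W'$ it is a local homeomorphism outside a polyhedron of dimension at most $n-2$.

\smallskip
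\emph{Step 2: arcs between the holes.} We find disjoint proper PL arcs $\alpha_1,\dots,\alpha_j$ in $W'$ such that:
\begin{itemize}
\item $\alpha_i$ joins the centre of the copy of $E_0$ in $M_{i-1}$ to the centre of the copy of $E_1$ in $M_i$;
\item $G$ is a local homeomorphism along $\alpha_i$, and embeds $\alpha_i$ as an unknotted proper arc of $S$.
\end{itemize}
Let $r$ be the gauge of $S$ centred at $o$, so that $r(o)=0$ and $r=1$ on $\partial S$. From each of the two endpoints we can descend towards $c$, within its cone, with $r\circ G$ strictly decreasing. In the bottom cone, lift the segment to $o$; this is possible because $o$ is close to $0$. In a shell $S\setminus\inte U_P$, first move near $\partial S$, descending slowly, to a ray from $o$ that meets $U_P$ only at $o$. Then follow that ray.

Near $c$ the map $G$ is conical, and the branch set does not disconnect the link of $c$. So one of the two paths can be redirected, still descending, to meet the other. Since $n\ge3$, choosing the paths in general position makes the resulting arcs disjoint, keeps them off the branch set, and makes each image embedded. Each image consists of two $r$-monotone strands joined at a minimum. Such an arc is unknotted, because a level-preserving isotopy straightens the two strands.

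\smallskip
\emph{Step 3: joining the holes to the bottom.} The map $G$ is injective and locally homeomorphic on the union of $\alpha_i$ with the two slits at its ends. It therefore embeds a regular neighbourhood $V_i$ of this union. Take the $V_i$ disjoint from each other and from the lid. By the isotopy theorem we can write $V_i=D\times[0,1]$, where $D$ is a $d$-ball, so that the two slits are $E\times\{0\}$ and $E\times\{1\}$ for a flat $(d-1)$-ball $E\subset\inte D$.

For each $i$, take a new copy of $S$ and cross-glue it to $W'$ along the strip $E\times[0,1]$ and its image under $G$. This gives an oriented PL manifold $X$. The map $G$ and the identity on the new copies define a positive map $X\to S$.

We claim that $X$ is a ball. Since $G(\alpha_i)$ is unknotted, the product structure on $G(V_i)$ extends to $S\cong D'\times[0,1]$, where $D'$ is a $d$-ball with $D\subset\inte D'$. Cross-gluing $D$ and $D'$ along $E$ gives an annulus $A$, one of whose boundary spheres is $\partial D$. Thus the operation replaces $D\times[0,1]$ by $A\times[0,1]$. Up to PL homeomorphism, it drills a tunnel along $\alpha_i$. The holes and tunnels form a chain, whose union (for $j\ge1$) is an $n$-ball meeting $\partial W$ in a $d$-ball. So $X$ is a PL $n$-ball.

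In $\partial X$, the boundary of the $i$th new copy of $S$ is cross-glued to $M_{i-1}$ along $E_0$ and to $M_i$ along $E_1$. Hence $\partial X$ consists of the lid, the set $\Delta\setminus\inte\Delta_s$, and $Y_j^\pm$. Map $\partial W$ onto $\partial X$ by the identity on the first two parts and by the rescaled parametrization of Lemma \ref{param} on $\Delta_s$. Extend this to a PL homeomorphism $W\to X$, which preserves orientation because it fixes the lid. Its composition with $X\to S$ is the required map.
\end{proof}

\subsection{Construction of $F$}
Repeated reflection of $\Delta$ in its facets gives a triangulation $\T_0$ of $\R^d$ with labelled vertices. It is cut out by the hyperplanes $x_i\in\mathbb Z$ and $x_i\pm x_j\in2\mathbb Z$. For an integer $\lambda\ge2$, the triangulations $\T_k=\lambda^{-k}\T_0$ are nested. We write $\sigma\in\T_k$ for its $d$-simplices. The label-preserving similarity $\pi_\sigma\colon\sigma\to\Delta$ carries the simplices of $\T_{k+1}$ in $\sigma$ to those of $\T_1$ in $\Delta$.

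\smallskip
\emph{Constants.} We choose them in the following order.
\begin{enumerate}
\item Put $\vartheta=\eps/(2d)$, and choose $\Lambda$ with $(\Lambda/2)^\vartheta>4$. This fixes $S$, the maps $\gamma_j^\pm$ and $N_0$.
\item Put $N_1=N_0+d(d+1)$ and $m=C_dN_1$, where $C_d$ is the dimensional constant appearing below. Let $\mathcal M=\{\psi_j^\pm:j\le m\}$.
\item Choose $\eta\in(0,1/4)$ small, depending only on $S$, as specified below.
\item Take $s=J/\lambda$, with $J$ so large that the following holds for every $\lambda\ge2J$. On each simplex of $\T_1$ in $\Delta$, every $\psi\in\mathcal M$ has oscillation at most $\eta/4$ and a tiling with at most $N_1$ tiles.
\item Finally, choose $\lambda\ge\max(2J,\sqrt d/\eta)$ large.
\end{enumerate}
The choice in (4) is possible for two reasons. The oscillation is $O(1/(s\lambda))=O(1/J)$. Also, by Lemma \ref{param} and compactness, a set of sufficiently small diameter meets at most $N_0$ tiles of each of the finitely many maps $\gamma_j^\pm$, $j\le m$.

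\smallskip
\emph{Horizontal planes.} We set $F(x,y)=(x,y)$ for $y\ge1$, and $F(x,\lambda^{-k})=\phi_k(x)$. Here $\phi_0(x)=(x,1)$, and the continuous maps $\phi_k\colon\R^d\to\HH$ are defined inductively. Let $h_k$ be the last coordinate of $\phi_k$. We maintain the following property, which holds for $k=0$.
\begin{itemize}
\item[$(*)$] On each $\sigma\in\T_{k+1}$, the map $\phi_k$ has a tiling with at most $N_1$ tiles, and $|\phi_k(x)-\phi_k(\tilde x)|\le\eta h_k(x)$ for all $x,\tilde x\in\sigma$.
\end{itemize}
Let $\sigma\in\T_{k+1}$ have vertices $w_0,\dots,w_d$, in the order of their labels. Put $h_\sigma=h_k(w_0)$, and define an affine map $A_\sigma$ of $\R^n$ by
\[
A_\sigma(0)=\phi_k(w_0),\qquad A_\sigma(b_i)=\phi_k(w_i)+h_k(w_i)b_i .
\]
By $(*)$,
\[
A_\sigma(u)=\phi_k(w_0)+h_\sigma(u+R_\sigma u),
\]
where $R_\sigma$ is linear and $\|R_\sigma\|\le C(S)\eta$. Let $S'$ be the $\frac18$-neighbourhood of $S$. We choose $\eta$ so small that $\|R_\sigma\|\le\frac18$, that $|R_\sigma u|\le\frac18$ on $S'$, and that $B(0,4\eta)\subset\frac12S$. Then
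\begin{equation}\label{height}
(A_\sigma u)_n\ge h_\sigma/2\quad(u\in S'),\qquad (A_\sigma u)_n\ge\Lambda h_\sigma\quad(u\in Z).
\end{equation}
We shall set
\begin{equation}\label{next}
\phi_{k+1}=A_\sigma\circ\psi_\sigma\circ\pi_\sigma\quad\text{on }\sigma,
\end{equation}
with $\psi_\sigma\in\mathcal M$ to be chosen below. On $\partial\sigma$, this map is the linear interpolation of the vertex values $\phi_k(w_i)+h_k(w_i)b_i$. These depend only on the labelled vertices. So $\phi_{k+1}$ is already determined on the $(d-1)$-skeleton of $\T_{k+1}$, and it is continuous for any choice of the $\psi_\sigma$. It also satisfies $(*)$ for any choice, by (4) and \eqref{height}.

\smallskip
\emph{Vertical walls.} Let $I_k=[\lambda^{-k-1},\lambda^{-k}]$. Consider the faces $\rho$ of $\T_{k+1}$ of dimension less than $d$, in order of increasing dimension. Extend $F$ from the relative boundary of $\rho\times I_k$ to $\rho\times I_k$ by coning from its centre. We send the centre to a point
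\[
c_\rho\in B(\phi_k(w),\eta h_k(w)),
\]
where $w$ is a vertex of $\rho$. The boundary of $\rho\times I_k$ has at most $N_1$ tiles on its top, inherited from one adjacent $d$-simplex, one tile on its bottom, and the tiles of the walls already constructed. By induction their number is bounded by a dimensional multiple of $N_1$. A volume estimate therefore allows us to choose $c_\rho$ at distance at least $\delta h_k(w)$ from the affine hulls of their images, with $\delta=\delta(n,N_1,\eta)>0$. The cones over these tiles then form a tiling for $F$ on $\rho\times I_k$.

\smallskip
\emph{Filling the prisms.} Identify $\sigma\times I_k$ with $W$, using $\pi_\sigma$ and the increasing affine map $I_k\to[0,1]$. Give $W$ the induced orientation. Let $g_\sigma=A_\sigma^{-1}\circ F$ on the lid. This map has a tiling with at most $C_dN_1=m$ tiles, and it equals $\frac12\iota$ on $\partial\Delta$. The set $\phi_k(\sigma)$ and the points $c_\rho$, $\rho\subset\sigma$, lie within $3\eta h_\sigma$ of $\phi_k(w_0)$. By convexity, $g_\sigma$ takes values in $\frac12S$. So Lemma \ref{ext} applies to $g_\sigma$.

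We need extensions with uniformly bounded distortion. All the constants, including $\lambda$, are now fixed. Whatever choices from $\mathcal M$ were made earlier, the following two statements hold.
\begin{itemize}
\item The tiling of the lid belongs to a fixed finite list. Indeed, it arises by restriction and coning from the tilings of members of $\mathcal M$ on simplices of $\T_1$, or from the affine map $\phi_0$.
\item The map $g_\sigma$ is bi-Lipschitz on each tile, with a fixed constant. On the top this follows from \eqref{next} and the finiteness of $\mathcal M$, since $h_\sigma$ is comparable to the corresponding number for the parent of $\sigma$. On the walls it follows inductively from the choice of $c_\rho$.
\end{itemize}
Let $\mathcal G$ be the family of all maps that satisfy the hypotheses of Lemma \ref{ext} and these two statements. For each tiling in the list, the corresponding part of $\mathcal G$ is a compact subset of a finite-dimensional space of Lipschitz maps.

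Fix an orientation of $W$. For $g\in\mathcal G$, let $G_g$ be the extension given by Lemma \ref{ext}. It is Lipschitz and its Jacobian has a positive lower bound. Suppose $\tilde g\in\mathcal G$ has the same tiling and is close to $g$. Extend $\tilde g-g$ by zero to the bottom, and then to $W$ with small supremum norm and small Lipschitz constant. Adding this to $G_g$ gives an extension $W\to S'$ of $\tilde g$ with the same bottom values as $G_g$. Its Lipschitz constant is at most doubled, and the lower bound on its Jacobian is at most halved.

Finitely many such neighbourhoods cover $\mathcal G$. So there is $K_0$ such that, for either orientation, every $g\in\mathcal G$ has a Lipschitz extension $G\colon W\to S'$ with $|DG|^n\le K_0J_G$ a.e.\ and with bottom values in $\mathcal M$.

Choose such an extension $G$ of $g_\sigma$. Put $F=A_\sigma\circ G$ on $\sigma\times I_k$, and let $\psi_\sigma$ be the restriction of $G$ to the bottom. This completes the induction. The resulting map $F$ is locally Lipschitz, and $F(\HH)\subset\HH$ by \eqref{height}. The maps $A_\sigma$ and the identifications of the prisms with $W$ have uniformly bounded distortion. Hence $F$ is quasiregular.

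\subsection{The exceptional set}
Call an index $k\ge1$ \emph{good} for $\xi\in\R^d$ if $\xi$ lies in none of the sets $\pi_\sigma^{-1}(\Delta_s)$, $\sigma\in\T_k$. By $(*)$, \eqref{height} and \eqref{next},
\begin{equation}\label{growth}
h_k(\xi)\ge\tfrac14h_{k-1}(\xi)\ \text{ for all }k,\qquad h_k(\xi)\ge\tfrac\Lambda2h_{k-1}(\xi)\ \text{ for good }k .
\end{equation}
Let $\mathcal E_k$ be the set of points with at most $\vartheta k$ good indices in $\{1,\dots,k\}$, and let $\mathcal E=\limsup_k\mathcal E_k$.

The simplex $\Delta_s$ has diameter $\sqrt d\,J/\lambda$. It therefore meets at most $N_2$ simplices of $\T_1$, where $N_2=N_2(d,J)$ is independent of $\lambda$. For a point $\xi$, choose nested simplices $\sigma_i\in\T_i$ containing it. Given $\sigma_i$, there are $\lambda^d$ possibilities for $\sigma_{i+1}$, but at most $N_2$ if $i$ is not good. Summing over the possible sets of good indices, we see that the part of $\mathcal E_k$ in a fixed simplex of $\T_1$ is covered by at most $2^kN_2^k\lambda^{d\vartheta k}$ simplices of $\T_{k+1}$. Consequently
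\[
\dim\mathcal E\le d\vartheta+\frac{\log(2N_2)}{\log\lambda}<\eps,
\]
provided $\lambda$ was chosen large enough in (5).

If $\xi\notin\mathcal E$, then \eqref{growth} gives, for all large $k$,
\[
F_n(\xi,\lambda^{-k})=h_k(\xi)\ge\bigl((\Lambda/2)^\vartheta/4\bigr)^k\longrightarrow\infty .
\]
Every point of a cone with vertex $\xi$, near $\xi$, lies at bounded hyperbolic distance from one of the points $(\xi,\lambda^{-k})$. The positive function $F_n$ satisfies \eqref{qm} with $g=0$, since the proof of Lemma \ref{adm} does not use boundedness when the heterogeneous term vanishes. Harnack's inequality (H) now shows that $F_n\to\infty$ nontangentially at $\xi$. This proves Proposition \ref{F}, and with it Theorem \ref{B}. \qed

\end{document}
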